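\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Limit laws for the empirical transportation cost]{Dominance of the second chaos and limit laws for the empirical quadratic transportation cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_1,\dots,X_n$ be independent points with a smooth positive density on a bounded convex domain of $\R^d$, $d\ge2$. Let $W_n$ be the squared quadratic Wasserstein distance between their empirical measure and their common law. We determine the order of the variance and the limit law of $W_n$ in every dimension. For $d\le4$, the term of order two dominates the chaos decomposition of $W_n$. This gives a non-Gaussian limit of Rosenblatt type for $d=2,3$, and a Gaussian limit with a logarithmic normalization for $d=4$. For $d\ge5$, the variance has order $n^{-1-4/d}$ and the limit is Gaussian. The proofs rest on a linearization of the optimal potential, valid up to the boundary, whose error is the square of the typical displacement.
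\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivation}
The distance from an empirical measure to the law that produced it is a basic object in probability and statistics. Let $X_1,\dots,X_n$ be independent with law $\mu$ on $\R^d$, let $\mu_n=\frac1n\sum_i\delta_{X_i}$, and put
\[
W_n=W_2^2(\mu_n,\mu)=\min_\pi\int|x-y|^2\,d\pi(x,y),
\]
where $\pi$ runs over the couplings of $\mu$ and $\mu_n$. This variable is the cost of the random matching problem. It is also a natural goodness-of-fit statistic, and for that use one wants its asymptotic distribution.

The size of $W_n$ is well understood. For regular $\mu$, its mean has order $n^{-2/d}$ if $d\ge3$, and order $n^{-1}\log n$ if $d=2$ (see \cite{AKT}). The constant in the plane was predicted in \cite{CLPS} by linearizing the Monge--Amp\`ere equation, and was established in \cite{AST} and \cite{AGT}. Much less is known about fluctuations. We recall the closest results.
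\begin{itemize}
\item For $d=1$, $nW_n$ converges to a quadratic functional of the Brownian bridge \cite{BGU}. The proof uses the explicit form of the optimal coupling.
\item In any dimension, del Barrio and Loubes \cite{BL} proved a central limit theorem for $W_2^2(\mu_n,\nu)$ at rate $\sqrt n$. Its limiting variance is zero when $\nu=\mu$.
\item Ledoux \cite{Le} studied the fluctuations of the linearized cost, a dual Sobolev norm. He conjectured that in the plane $n(W_n-\E W_n)$ has a non-Gaussian limit.
\item For uniform points on a torus of dimension $2$ or $3$, Goldman and Huesmann \cite{GH} found the Gaussian scaling limit of the displacement field. They used the large-scale regularity theory of \cite{GHO}.
\end{itemize}
To our knowledge, the limit law of $W_n$ itself has remained open for $d\ge2$. The statistical consequences of this gap are discussed in \cite{HMS}. The Poincar\'e inequality gives $\Var W_n\le Cn^{-1}\E W_n$, which turns out to be too large in all these dimensions.

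Our results have an analogue in the work of Chronopoulou, Tudor and Viens \cite{CTV} on Hermite processes. They expand a quadratic variation into chaoses and show that the term of order two dominates all the others in $L^2$. The limit is then a Rosenblatt variable, however nonlinear the underlying process. We show that the same mechanism governs $W_n$ up to dimension four.

\subsection{Main results: summary and discussion}
Throughout, $\Omega\subset\R^d$ is open, bounded and convex, and $d\ge2$. The probability measure $\mu$ on $\Omega$ has a density $f$ which is positive and $C^2$ in a neighbourhood of $\overline\Omega$. We assume no smoothness of $\partial\Omega$, so the uniform law on the cube is included. Let
\[
L\eta=-f^{-1}\operatorname{div}(f\nabla\eta)
\]
with Neumann boundary conditions. Denote its eigenvalues by $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$, and let $(e_k)$ be a corresponding orthonormal basis of $L^2(\mu)$.

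\begin{theorem}\label{main}
The following hold as $n\to\infty$.
\begin{itemize}
\item If $d=2$ or $d=3$, then $n^2\Var W_n\to2\sum_{k\ge1}\lambda_k^{-2}$ and
\[
n\,(W_n-\E W_n)\longrightarrow\sum_{k\ge1}\frac{\xi_k^2-1}{\lambda_k}\quad\text{in law},
\]
where the $\xi_k$ are independent standard normal variables.
\item If $d=4$, then $\Var W_n\sim\frac{|\Omega|}{16\pi^2}\,n^{-2}\log n$, and $(W_n-\E W_n)/\sqrt{\Var W_n}$ converges in law to $N(0,1)$.
\item If $d\ge5$, then $c\,n^{-1-4/d}\le\Var W_n\le C\,n^{-1-4/d}$ for some $c,C>0$, and $(W_n-\E W_n)/\sqrt{\Var W_n}$ converges in law to $N(0,1)$.
\end{itemize}
\end{theorem}

The first limit is the integral of the Wick square of the Gaussian field with covariance $L^{-1}$. It is the analogue, for this field, of the Rosenblatt variable. For the unit square it equals $\pi^{-2}\sum(\xi_{j,k}^2-1)/(j^2+k^2)$, summed over the integers $j,k\ge0$ that are not both zero. In dimension four, the constant does not depend on the density.

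The quadratic term responsible for these limits is explicit. Put
\[
h=n^{-1/d},\qquad\varrho=h\ \text{ if }d\ge3,\qquad\varrho=h\sqrt{\log n}\ \text{ if }d=2,
\]
and define
\[
g(x,y)=\sum_{k\ge1}\frac{e^{-h^2\lambda_k}}{\lambda_k}e_k(x)e_k(y),\qquad U_n=\frac1{n^2}\sum_{i\ne j}g(X_i,X_j).
\]

\begin{theorem}\label{dom}
For every $d\ge2$, $\Var(W_n-U_n)\le C\varrho^4/n$.
\end{theorem}

In \cite{CTV} the chaos expansion is finite and the product formula gives its kernels. No such formula exists for $W_n$. We bound all the remaining terms at once, by an estimate on the optimal map. Write this map from $\mu$ to $\mu_n$ as $T(x)=x+\nabla\varphi(x)$, with $\int\varphi\,d\mu=0$, and put
\[
u(x)=\frac1n\sum_{i=1}^ng(x,X_i).
\]
Let $\tn{\cdot}_p$ be the norm of $L^p(\Prob\otimes\mu)$. Call $q$ \emph{admissible} if $q=2$, or if $d\ge3$ and $2\le q<\infty$.

\begin{theorem}\label{pot}
For every admissible $q$, we have $\tn{\nabla\varphi}_{2q}\le C_q\varrho$ and $\tn{\varphi-u}_q\le C_q\varrho^2$.
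\end{theorem}

Several of our tools are borrowed. The passage from potentials to the cost through the Efron--Stein inequality is due to del Barrio and Loubes \cite{BL}, who used it at first order. Theorem \ref{pot} is in the spirit of \cite{GHO} and \cite{GH}, but our proof is different: it combines a Taylor identity with a Liouville theorem, by a compactness argument in the style of \cite{AL}.

For $d\ge5$, the variance of $U_n$ has the same order as the bound in Theorem \ref{dom}, so a further argument is needed. We show that the chaoses of order at least two carry no variance at low frequencies. We then use the differential equation for the characteristic function, as in \cite{NO}.

We do not identify the centering $\E W_n$ to the precision of the fluctuations. For $d\ge5$, we do not prove that $n^{1+4/d}\Var W_n$ converges. The two-sample problem is not treated.

\section{Preliminaries}
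We take $n$ large. The constants $c,C>0$ may depend on $\Omega$, $f$ and the exponents involved, but never on $n$. The norm of $L^p(\mu)$ is $\|\cdot\|_p$. By convexity,
\begin{equation}\label{vol}
|\Omega\cap B(x,r)|\ge cr^d\qquad(x\in\overline\Omega,\ 0<r\le\diam\Omega).
\end{equation}
The maximal function $\cM v(x)=\sup_{r>0}r^{-d}\int_{\Omega\cap B(x,r)}|v|$ is bounded on $L^p(\mu)$ for $p>1$. If $v$ is Lipschitz, integration along rays gives
\begin{equation}\label{ray}
\int_{\Omega\cap B(x,r)}|v-v(x)|\le r^{d+1}\cM(\nabla v)(x).
\end{equation}
Averaging over the part of $\Omega$ in the ball with diameter $[x,y]$, we deduce
\begin{equation}\label{haj}
|v(x)-v(y)|\le C|x-y|\big(\cM(\nabla v)(x)+\cM(\nabla v)(y)\big).
\end{equation}

\subsection{Chaos decomposition of a symmetric statistic}
A square integrable symmetric function of $X=(X_1,\dots,X_n)$ has an orthogonal Hoeffding decomposition
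\[
F=\E F+\sum_{m=1}^nF_m,\qquad F_m=\sum_{i_1,\dots,i_m\ \mathrm{distinct}}a_m(X_{i_1},\dots,X_{i_m}).
\]
The kernel $a_m$ is symmetric and centered in each variable, and
\begin{equation}\label{iso}
\E F_m^2=m!\,n(n-1)\cdots(n-m+1)\,\|a_m\|^2_{L^2(\mu^{\otimes m})}.
\end{equation}
Let $X'$ be obtained from $X$ by replacing $X_1$ with an independent copy $X_1'$. Since $(X,X')$ is exchangeable, the Efron--Stein identity \cite{ES} reads
\begin{equation}\label{es}
\sum_{m\ge1}m\,\E F_m^2=n\,\E\big[(F(X)-F(X'))_+^2\big].
\end{equation}
We also use the following consequence of Bernstein's inequality, for centered i.i.d.\ variables $\zeta_i$:
\begin{equation}\label{bern}
\Big\|\frac1n\sum_{i=1}^n\zeta_i\Big\|_{L^p}\le C_p\big(n^{-1/2}\|\zeta_1\|_{L^2}+n^{-1}\|\zeta_1\|_{L^\infty}\big).
\end{equation}

\subsection{The weighted Laplacian}
Let $P_t=e^{-tL}$, with kernel $p_t$ relative to $\mu$. The operator $L^{-1}$ acts on functions of mean zero. We need three known facts.

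First, for $0<t\le1$ and at every point of $\Omega$,
\begin{equation}\label{heat}
p_t\le Ct^{-d/2},\qquad|\nabla P_t\eta|^2\le CP_t(|\nabla\eta|^2),\qquad|\nabla P_t\eta|^2\le Ct^{-1}P_t(\eta^2).
\end{equation}
The first bound follows from the Sobolev inequality \cite{Da}. The others are the Bakry--\'Emery estimates. They hold because $\Omega$ is convex and $\log f$ has a bounded Hessian (see \cite[Section 6]{AGS}).

Second, Weyl's law holds \cite{BS}:
\begin{equation}\label{weyl}
\#\{k:\lambda_k\le K\}\sim(2\pi)^{-d}|B(0,1)|\,|\Omega|\,K^{d/2}.
\end{equation}

Third, let $q$ be admissible and $q'=q/(q-1)$. For $\gamma\in L^2(\mu)$ of mean zero,
\begin{equation}\label{ell}
\|L^{-1}\gamma\|_{W^{2,q'}(\Omega)}\le C\|\gamma\|_{q'}.
\end{equation}
For constant $f$, this is \cite[Theorem 3.2.1.3]{Gr} when $q=2$ and \cite{AJ} when $q>2$. In general, $\eta=L^{-1}\gamma$ solves the Neumann problem $-\Delta\eta=\gamma+\nabla\log f\cdot\nabla\eta$. The gradient term is absorbed by interpolation. Moreover $\|\eta\|_{q'}\le C\|\gamma\|_{q'}$, because $P_t\gamma$ decays exponentially in $L^{q'}$. This gives \eqref{ell}.

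Taking $t$ of order $1/K$ in \eqref{heat}, we obtain for $K\ge\lambda_1$
\begin{equation}\label{spec}
\sum_{\lambda_k\le K}e_k(x)^2\le CK^{d/2},\qquad\sum_{\lambda_k\le K}|\nabla e_k(x)|^2\le CK^{1+d/2}.
\end{equation}
Summation over dyadic blocks of eigenvalues gives, uniformly in $x$,
\begin{equation}\label{gb}
|g|\le Cn\varrho^2,\quad|\nabla_xg|\le Cnh,\quad\int\big(|\nabla_xg|^2+|\nabla_yg|^2\big)(x,y)\,d\mu(y)\le Cn\varrho^2.
\end{equation}
By \eqref{bern}, it follows that
\begin{equation}\label{ub}
\tn{\nabla u}_p\le C_p\varrho\qquad(p<\infty).
\end{equation}

We also need a smoothing operator that acts simply on derivatives. Fix a smooth probability density $\vartheta$ with compact support in $\Omega$. For $0<s\le1/2$, put
\[
S_s\eta(x)=\int\eta\big((1-s)x+sz\big)\vartheta(z)\,dz=\int k_s(x,y)\eta(y)\,dy.
\]
The kernel $k_s$ is at most $Cs^{-d}$ and vanishes for $|x-y|>s\diam\Omega$. The operators $S_s$ are uniformly bounded on each $L^p(\mu)$. They satisfy $\nabla S_s=(1-s)S_s\nabla$ and
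\begin{equation}\label{smooth}
\|S_s\eta-\eta\|_p\le Cs\|\nabla\eta\|_p,\qquad\|\nabla S_s\eta-\nabla\eta\|_p\le Cs\|\eta\|_{W^{2,p}}.
\end{equation}

\subsection{The optimal map}
We refer to \cite{Vi} for the following standard facts. The map $T$ is the gradient of the convex function $\psi=|x|^2/2+\varphi$. The cells $A_i=\{T=X_i\}$ are convex and have $\mu$-measure $1/n$. We write
\[
D=\nabla\varphi,\qquad T_t(x)=x+tD(x),\qquad\cC=\tfrac12W_n.
\]
The dual potential is
\begin{equation}\label{bdef}
b(y)=\min_{x\in\overline\Omega}\big\{\varphi(x)+\tfrac12|x-y|^2\big\}.
\end{equation}
When $y=T(x)$, the minimum is attained at $x$. For every probability measure $\nu$ on $\Omega$, therefore,
\begin{equation}\label{dual}
\tfrac12W_2^2(\nu,\mu)\ge\int b\,d\nu,\qquad\text{with equality for }\nu=\mu_n.
\end{equation}

The next lemma is a form of the $L^\infty$ estimate of \cite{BJR}. It says that a long displacement is never isolated.

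\begin{lemma}\label{mono}
Let $y\in\Omega$, let $x$ be a minimizer in \eqref{bdef}, and let $r=|x-y|$.
\begin{itemize}
\item[(a)] $|D|\ge r/4$ almost everywhere on $\Omega\cap B(\frac{x+y}2,\frac r4)$.
\item[(b)] $\int_{\Omega\cap B(x,r)}|\varphi-a|\ge cr^{d+2}$ for every $a\in\R$.
\item[(c)] $|b(y)-\varphi(z)|\le C\big(\cM D(z)^2+|z-y|^2\big)$ at every point $z$ interior to a cell.
\end{itemize}
\end{lemma}

\textbf{Proof.} Let $z$ belong to the set in (a), and put $z_t=x+t(z-x)$. The convex function $t\mapsto\psi(z_t)-z_t\cdot y$ is minimal at $0$, so it is nondecreasing on $[0,1]$. Hence
\[
\frac d{dt}\varphi(z_t)\ge(y-z_t)\cdot(z-x)\ge(y-z)\cdot(z-x)\ge\frac{3r^2}{16}.
\]
At $t=1$ this gives (a), since $|z-x|\le3r/4$. It also gives $\varphi(z)-\varphi(z_{1/2})\ge3r^2/32$. Integrating in $z$ and using \eqref{vol}, we get (b).

Now let $z$ be as in (c). By (a), either $r\le|z-y|$ or $r\le C\cM D(z)$. Thus $|x-z|\le C(\cM D(z)+|z-y|)$. Also $|D(z)|\le C\cM D(z)$. The convexity of $\psi$ gives
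\[
\varphi(z)+\tfrac12|z-y|^2\ge b(y)\ge\varphi(x)\ge\varphi(z)+D(z)\cdot(x-z)-\tfrac12|x-z|^2,
\]
and (c) follows. \qed

\section{Linearization of the optimal potential}
We prove two inequalities. The first bounds $\varphi-u$ by the square of the displacement. The second bounds the square of the displacement by a small multiple of $\varphi-u$. Together they give Theorem \ref{pot}.

The Taylor remainders will be controlled by the function
\[
Z(y)=h^{-d}\int_0^1\!\!\int\mathbf 1_{\{|T_t(x)-y|\le h\diam\Omega\}}\,|D(x)|^2\,d\mu(x)\,dt.
\]

\begin{lemma}\label{Zlem}
For $q\ge2$, $\tn Z_q\le C\big(\tn D_{2q}^2+h^2\big)$.
\end{lemma}

\textbf{Proof.} Tile $\R^d$ by boxes of side $h$. Let $N_B$ be the number of sample points in the box $B$. Let $N(x)\ge1$ be this number for the box containing $T(x)$. Since $T$ is monotone,
\[
|T_t(x)-T_t(x')|\ge\max\big\{(1-t)|x-x'|,\ t|T(x)-T(x')|\big\}.
\]
Fix $t$ and $y$, and let $E=\{x:|T_t(x)-y|\le h\diam\Omega\}$. Then $E$ or $T(E)$ has diameter at most $Ch$. In both cases $\int_EN^{-1}d\mu\le Ch^d$, since the preimage of one box contributes at most $1/n=h^d$. H\"older's inequality on $E$, followed by integration in $t$ and $y$, gives
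\begin{equation}\label{Zw}
\|Z\|_q^q\le C\int|D|^{2q}N^{q-1}\,d\mu.
\end{equation}
The set $\{|D|\le h\}$ contributes at most $Ch^{2q}$ in expectation.

Let $r=2^jh\le\diam\Omega$ with $j\ge0$, and group the boxes into cubes $Q$ of side $r$. Put
\[
m(Q)=\int_{T^{-1}(Q)}N^{q-1}d\mu=h^d\sum_{B\subset Q}N_B^q.
\]
By Lemma \ref{mono}(a), at most $Cr^{-d}\mu(|D|\ge r/4)$ cubes contain a point $T(x)$ with $r<|D(x)|\le2r$. For any constant $K$, the contribution of $\{r<|D|\le2r\}$ to \eqref{Zw} is therefore at most
\begin{equation}\label{two}
CKr^{2q}\mu(|D|\ge r/4)+Cr^{2q}\sum_Q\big(m(Q)-Kr^d\big)_+.
\end{equation}
The first terms sum over $j$ to at most $CK\|D\|_{2q}^{2q}$.

The second term increases when points are added. Its expectation is thus at most twice its expectation for a Poisson number of points with mean $n$. In that model, the $N_B$ are independent Poisson variables with bounded means. Choose $K\ge1+\sup_B\E N_B^q$. Rosenthal's inequality then gives
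\[
\E\big(m(Q)-Kr^d\big)_+\le C_p\,r^d(h/r)^{dp/2}\qquad(p\ge2).
\]
At most $Cr^{-d}$ cubes meet $\Omega$. If $dp>4q$, the expectations of the second terms in \eqref{two} sum over $j$ to at most $Ch^{2q}$. \qed

\begin{proposition}\label{apriori}
For admissible $q$, $\tn{\varphi-u}_q\le C\big(\tn D_{2q}^2+\varrho^2\big)$.
\end{proposition}

\textbf{Proof.} Let $\gamma\in L^2(\mu)$ have mean zero and $\|\gamma\|_{q'}\le1$. Put $\eta=L^{-1}\gamma$ and $S=S_h$. Then
\[
\int\gamma\varphi\,d\mu=\int\nabla\eta\cdot D\,d\mu,\qquad\int\gamma u\,d\mu=\int P_{h^2}\eta\,d(\mu_n-\mu).
\]
Since $T$ sends $\mu$ to $\mu_n$, Taylor's formula gives
\[
\int S\eta\,d(\mu_n-\mu)=\int\nabla S\eta\cdot D\,d\mu+\int_0^1(1-t)\int\nabla^2S\eta(T_t)[D,D]\,d\mu\,dt.
\]
The last term is bounded by $C\int_\Omega|\nabla^2\eta|Z$. From \eqref{ell} and \eqref{smooth} we obtain
\begin{equation}\label{tay}
\Big|\int\gamma\varphi\,d\mu-\int S\eta\,d(\mu_n-\mu)\Big|\le C\big(h\|D\|_q+\|Z\|_q\big).
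\end{equation}

Next, $\eta=P_{h^2}\eta+\int_0^{h^2}P_t\gamma\,dt$. Hence $(S\eta-P_{h^2}\eta)(y)=\int a(x,y)\gamma(x)\,d\mu(x)$, where
\[
a(x,\cdot)=(S-I)g(x,\cdot)+\int_0^{h^2}Sp_t(x,\cdot)\,dt.
\]
The function $Sp_t(x,\cdot)$ is at most $Cn$ and has integral at most $C$. With \eqref{gb} and \eqref{smooth}, this gives $\|a(x,\cdot)\|_\infty\le Cn\varrho^2$ and $\|a(x,\cdot)\|_2^2\le Cn\varrho^4$. By \eqref{bern}, the function $v(x)=\int a(x,y)\,d(\mu_n-\mu)(y)$ satisfies $\tn v_q\le C\varrho^2$.

Since $\varphi-u$ has mean zero, taking the supremum over $\gamma$ in \eqref{tay} yields
\[
\|\varphi-u\|_q\le C\big(h\|D\|_q+\|Z\|_q+\|v\|_q\big).
\]
Lemma \ref{Zlem} completes the proof. \qed

\medskip
The converse inequality comes from a Liouville theorem. We write $B_R=B(0,R)$.

\begin{lemma}\label{liou}
Let $U\subset\R^d$ be open and convex, with $0\in\overline U$ and $|U\cap B_R|\ge cR^d$ for all $R$. Let $\phi$ be a function on $U$ such that
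\begin{itemize}
\item $|z|^2/2+\phi$ is convex, and its gradient preserves Lebesgue measure on $U$;
\item $|\nabla\phi(z)|\le C(1+|z|)^\alpha$ for some $\alpha<1$;
\item $\int_{U\cap B_R}|\phi|\le CR^d$ for all $R\ge1$.
\end{itemize}
Then $\phi$ is constant.
\end{lemma}

\textbf{Proof.} Put $\Theta(z)=z+\nabla\phi(z)$. Displacement interpolation between two densities bounded by $1$ has density bounded by $1$ (see \cite{Mc}). Apply this to the restriction of $\Theta$ to bounded sets, and let these sets increase to $U$. Since $U$ is convex, we get
\[
\int_U\chi(z+t\nabla\phi(z))\,dz\le\int_U\chi(z)\,dz
\]
for $0\le t\le1$ and all nonnegative $\chi\in C_c^\infty(\R^d)$. Differentiation at $t=0$ gives $\int_U\nabla\chi\cdot\nabla\phi\le0$. Thus $\phi$ is a weak Neumann subsolution of Laplace's equation on $U$.

Let $\phi^*(y)=\sup_{z\in U}\{-\phi(z)-|z-y|^2/2\}$. Then
\begin{equation}\label{conj}
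\phi^*\ge-\phi,\qquad\phi^*(\Theta(z))=-\phi(z)-\tfrac12|\nabla\phi(z)|^2\le-\phi(z).
\end{equation}
The function $|y|^2/2+\phi^*$ is convex and finite on $U$, and its gradient is almost everywhere the inverse of $\Theta$. So $\phi^*$ satisfies the first two hypotheses, and it is also a Neumann subsolution. By \eqref{conj} and the sublinear growth of $\nabla\phi$, the averages of $(\phi^*)_+$ on $U\cap B_R$ are bounded.

Convex sets satisfy volume doubling and the Poincar\'e inequality at all scales. Moser's estimates therefore hold on $U$ (see \cite[Chapter 8]{BB}), with constants independent of $R$. The first says that a subsolution is bounded above on $U\cap B_R$ by a multiple of the average of its positive part on $U\cap B_{2R}$. The second says that, for some $p>0$, the $L^p$ average of a nonnegative supersolution on $U\cap B_R$ is at most a multiple of its infimum there.

By the first estimate, $m=\sup\phi$ and $m^*=\sup\phi^*$ are finite. Apply the second to $m-\phi$ and $m^*-\phi^*$. For each $\varepsilon>0$, the sets $\{\phi<m-\varepsilon\}$ and $\{\phi^*<m^*-\varepsilon\}$ then have measure $o(R^d)$ in $B_R$. For large $R$, the measure-preserving map $\Theta$ sends $U\cap B_R$ into $B_{2R}$. Hence some $z$ satisfies both $\phi(z)\ge m-\varepsilon$ and $\phi^*(\Theta(z))\ge m^*-\varepsilon$. By \eqref{conj}, $m+m^*\le0$. Thus $\phi\ge-\phi^*\ge-m^*\ge m$, and $\phi$ is constant. \qed

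\begin{proposition}\label{point}
For every $\Lambda\ge1$ there is $\delta\in(0,1)$, independent of $n$ and of the sample, with the following property. If $\varphi$ is differentiable at $x\in\Omega$ and $r=|D(x)|>0$, then at least one of these statements holds:
\begin{itemize}
\item[(i)] $\cM(\varphi-u)(x)>\Lambda r^2$;
\item[(ii)] $\cM(\nabla u)(x)>\delta r$;
\item[(iii)] $|(\mu_n-\mu)(Q)|>\delta|Q|$ for some dyadic cube $Q$ which meets $B(x,r/\delta)$ and has side in $(\delta r/2,\delta r]$.
\end{itemize}
\end{proposition}

\textbf{Proof.} Suppose not. Take counterexamples with $\delta_k\to0$, points $x_k$ and lengths $r_k$.

First, $r_k\to0$. Otherwise, along a subsequence, the failure of (iii) makes the empirical measures converge weakly to $\mu$. The transportation costs then tend to zero, while Lemma \ref{mono}(a) bounds them below by $cr_k^{d+2}$.

For the $k$th counterexample, put
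\[
U_k=(\Omega-x_k)/r_k,\qquad\phi_k(z)=r_k^{-2}\big(\varphi(x_k+r_kz)-u(x_k)\big).
\]
The failure of (i) and (ii), together with \eqref{ray}, gives
\begin{equation}\label{grow}
\int_{U_k\cap B_R}|\phi_k|\le\Lambda R^d+\delta_kR^{d+1}\qquad(R>0).
\end{equation}
Let $\ell=|\nabla\phi_k(z)|$. By Lemma \ref{mono}(b), $c\ell^{d+2}\le\Lambda(|z|+\ell)^d+(|z|+\ell)^{d+1}$. Therefore
\begin{equation}\label{sub}
|\nabla\phi_k(z)|\le C_\Lambda(1+|z|)^{(d+1)/(d+2)}.
\end{equation}

Pass to a subsequence along which $U_k$ converges locally to an open convex set $U$. By \eqref{vol}, $|U\cap B_R|\ge cR^d$ for all $R$. By \eqref{grow} and \eqref{sub}, we may assume that $\phi_k\to\phi$ locally uniformly on $U$. The gradients converge almost everywhere, by convexity.

Rescale $\mu$ and the empirical measure in the same way, and divide both by $r_k^df(x_k)$. The first measure converges vaguely to Lebesgue measure on $U$. So does the second, because (iii) fails. By \eqref{sub}, the preimages of a bounded set under the maps $z+\nabla\phi_k(z)$ stay in a fixed ball. Dominated convergence now shows that $z+\nabla\phi(z)$ preserves Lebesgue measure on $U$.

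Lemma \ref{liou} applies, so $\phi$ is constant. But Lemma \ref{mono}(a) gives $|\nabla\phi_k|\ge1/4$ on a subset of $U_k\cap B_1$ of measure at least $c$. This is a contradiction. \qed

\medskip
\textbf{Proof of Theorem \ref{pot}.} Let $R_\delta(x)$ be the supremum of the $r\le\diam\Omega$ for which (iii) holds, and zero if there are none. For a dyadic cube of side $\ell$, Bernstein's inequality bounds the probability of the discrepancy in (iii) by $2\exp(-c_\delta n\ell^d)$. At each scale, at most $C_\delta$ cubes are involved. Hence $\tn{R_\delta}_{2q}\le C_\delta h$.

By Proposition \ref{point}, almost everywhere,
\[
|D|^2\le\Lambda^{-1}\cM(\varphi-u)+\delta^{-2}\cM(\nabla u)^2+R_\delta^2.
\]
Take $L^q$ norms, and use \eqref{ub} and Proposition \ref{apriori}. This gives
\[
\tn D_{2q}^2\le C\Lambda^{-1}\tn D_{2q}^2+C_\Lambda\varrho^2.
\]
The left side is finite, since $|D|\le\diam\Omega$. Choosing $\Lambda\ge2C$ proves the first bound. The second follows from Proposition \ref{apriori}. \qed

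\section{Dominance of the second chaos}
We now pass from the potential to the cost. The next proposition contains Theorem \ref{dom}.

\begin{proposition}\label{ESprop}
The Hoeffding components of $F=W_n-U_n$ satisfy
\[
\sum_{m\ge1}m\,\E F_m^2\le C\varrho^4/n.
\]
\end{proposition}

\textbf{Proof.} Let $u_1=u-g(\cdot,X_1)/n$, which is independent of $X_1$. By \eqref{dual} and the definition of $U_n$,
\begin{align*}
W_n(X)-W_n(X')&\le\tfrac2n\big(b(X_1)-b(X_1')\big),\\
U_n(X)-U_n(X')&=\tfrac2n\big(u_1(X_1)-u_1(X_1')\big).
\end{align*}
By \eqref{gb}, $|u-u_1|\le C\varrho^2$. In view of \eqref{es} and symmetry, it is enough to prove
\begin{equation}\label{goal}
\E\int(b-u)^2\,d\mu+\E\int(b-u)^2\,d\mu_n\le C\varrho^4.
\end{equation}
Lemma \ref{mono}(c) gives $|b-\varphi|\le C(\cM D)^2$ almost everywhere. So Theorem \ref{pot} bounds the first integral.

For the second, write
\[
(b-u)(T(x))=\tfrac12|D(x)|^2+(\varphi-u)(x)+u(x)-u(T(x)).
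\]
Theorem \ref{pot} bounds the first two terms. By \eqref{haj}, the remaining difference is at most
\[
C|D(x)|\big(\cM(\nabla u)(x)+\cM(\nabla u)(T(x))\big).
\]
Since $|\nabla u-\nabla u_1|\le Ch$ and $u_1$ is independent of $X_1$,
\[
\E\int\cM(\nabla u)^4\,d\mu_n=\E\big[\cM(\nabla u)(X_1)^4\big]\le C\tn{\cM(\nabla u_1)}_4^4+Ch^4\le C\varrho^4.
\]
Now \eqref{ub} and the Cauchy--Schwarz inequality give \eqref{goal}. \qed

\medskip
\textbf{Proof of Theorem \ref{main} for $d\le4$.} By \eqref{iso},
\begin{equation}\label{varU}
\Var U_n=\frac{2(n-1)}{n^3}\,s_n,\qquad s_n=\sum_{k\ge1}\lambda_k^{-2}e^{-2h^2\lambda_k}.
\end{equation}

Let $d\le3$. Then $n\varrho^4\to0$, so Theorem \ref{dom} shows that $n(W_n-\E W_n-U_n)\to0$ in $L^2$. By \eqref{weyl}, $\sum_{k\ge1}\lambda_k^{-2}<\infty$. Thus $g$ converges in $L^2(\mu^{\otimes2})$ to $G=\sum_{k\ge1}\lambda_k^{-1}e_k\otimes e_k$, and
\[
n(W_n-\E W_n)-\frac1n\sum_{i\ne j}G(X_i,X_j)\longrightarrow0\quad\text{in }L^2.
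\]
For a finite partial sum of $G$, the stated limit follows from the central limit theorem and the law of large numbers. By \eqref{iso}, the rest of the series is uniformly small in $L^2$. This proves the convergence of the law and of the variance.

Let $d=4$. The right side of \eqref{weyl} equals $|\Omega|K^2/(32\pi^2)$. Summation by parts gives
\[
s_n\sim\frac{|\Omega|}{16\pi^2}\log h^{-2}=\frac{|\Omega|}{32\pi^2}\log n.
\]
Theorem \ref{dom} gives $\Var(W_n-U_n)\le Cn^{-2}=o(\Var U_n)$. It remains to show that $U_n$ is asymptotically normal. By Hall's theorem for degenerate $U$-statistics \cite[Theorem 1]{Ha}, this holds if
\[
\sum_{k\ge1}\lambda_k^{-4}e^{-4h^2\lambda_k}+n^{-1}\E\big[g(X_1,X_2)^4\big]=o(s_n^2).
\]
The sum is bounded. The second term is at most $Cs_n$, because $|g|\le C\sqrt n$ by \eqref{gb}. \qed

\section{Asymptotic normality in higher dimensions}
From now on $d\ge5$. Put
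\[
\sigma=h^2/\sqrt n,\qquad F=(\cC-\E\cC)/\sigma.
\]
By \eqref{weyl}, $s_n\le Cnh^4$, so $\tn u_2\le Ch^2$. Theorem \ref{pot}, Proposition \ref{ESprop} and \eqref{varU} give
\begin{equation}\label{upper}
\tn\varphi_2\le Ch^2,\qquad\sum_{m\ge1}m\,\E F_m^2\le C.
\end{equation}
This contains the upper bound on the variance.

The cost $\cC$ is the minimum of $\frac12\sum_i\int_{A_i}|x-X_i|^2d\mu$ over partitions into sets of measure $1/n$. It is thus Lipschitz in $X$. Its gradient in the $i$th point is almost everywhere given by
\[
V_i:=n\nabla_i\cC=n\int_{A_i}D\,d\mu=X_i-\bar x_i,
\]
where $\bar x_i$ is the $\mu$-barycenter of $A_i$. For $p\ge1$,
\begin{equation}\label{cell}
\frac1n\sum_i\big(|V_i|^p+(\diam A_i)^p\big)\le C_p\|D\|_p^p.
\end{equation}
For $V_i$, this is Jensen's inequality. For the diameter, choose $a\in\overline{A_i}$ with $|a-X_i|\ge\frac12\diam A_i$. The set $a+(A_i-a)/4$ lies in $\overline{A_i}$ and has measure at least $c/n$. On it, $|D|\ge\frac14\diam A_i$.

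\begin{proposition}\label{lower}
We have $\Var\cC\ge c\sigma^2$.
\end{proposition}

\textbf{Proof.} We test $\cC$ against a statistic of close pairs. Fix nonnegative, nonzero, smooth functions $\chi$ and $\omega$. Let $\chi$ have compact support in $\Omega$, and let $\omega$ be radial with support in $\{1<|z|<2\}$. For a small constant $\kappa$, put $r=\kappa h$ and
\[
\zeta(x,y)=\chi\Big(\frac{x+y}2\Big)\,\omega\Big(\frac{x-y}r\Big)\frac{x-y}{|x-y|},\qquad a=\frac{(\operatorname{div}_x-\operatorname{div}_y)(\zeta\,f\otimes f)}{f\otimes f}.
\]
The kernel $a$ is symmetric, has mean zero, and satisfies $|a|\le Cr^{-1}\mathbf 1_{\{|x-y|\le2r\}}$. Hence $G=\sum_{i<j}a(X_i,X_j)$ is centered and
\[
\E G^2\le C(n^2r^{d-2}+n^3r^{2d-2})\le Cn/r^2.
\]
Integration by parts gives
\begin{equation}\label{pair}
\E[\cC G]=\frac12\,\E\sum_{j\ge2}(V_j-V_1)\cdot\zeta(X_1,X_j).
\end{equation}

Suppose that $|X_1-X_j|\le2r$, and let $e$ be the direction of $X_1-X_j$. By monotonicity, $x\cdot e\ge x'\cdot e$ for $x\in A_1$ and $x'\in A_j$. A slab of width $w$ meets $A_1$ in measure at most $Cw(\diam A_1)^{d-1}$, while $\mu(A_1)=h^d$. Consequently
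\[
(V_j-V_1)\cdot e=(\bar x_1-\bar x_j)\cdot e-|X_1-X_j|\ge\frac{ch^d}{(\diam A_1)^{d-1}}-2r.
\]
The right side is always at least $-2r$. It is at least $r$ outside the event
\[
E=\{\diam A_1>c'\kappa^{-1/(d-1)}h\}.
\]
By \eqref{cell} and Theorem \ref{pot}, with $p=2(d^2-1)$, we have $\Prob(E)\le C\kappa^{2d+2}$.

The sum $\sum_{j\ge2}|\zeta(X_1,X_j)|$ has mean at least $c\kappa^d$ and second moment at most $C$. So \eqref{pair} is at least $r(c\kappa^d-C\kappa^{d+1})$. Fix $\kappa$ small. Then
\[
\Var\cC\ge\frac{(\E[\cC G])^2}{\E G^2}\ge\frac{ch^4}n.
\]
This is the claim. \qed

\medskip
The central limit theorem will follow from laws of large numbers for the optimal map. We obtain them from its stability when a small fraction of the sample is changed. Call two samples \emph{$\theta$-close} if they differ in at most $\theta n$ coordinates.

\begin{definition}
A sequence of statistics $\Phi=\Phi_n(X)$, with values in Hilbert spaces, is \emph{robust} if there are functions $\cN=\cN_n(X)\ge1$ such that:
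\begin{itemize}
\item $\sup_n\E\cN<\infty$ and $\|\Phi\|^4\le C\cN$;
\item for all $\Lambda,\varepsilon>0$ there is $\theta>0$, independent of $n$, such that $\|\Phi(X)-\Phi(X')\|\le\varepsilon$ for all $\theta$-close $X,X'$ in $\{\cN\le\Lambda\}$.
\end{itemize}
\end{definition}

Robustness is preserved by uniformly bounded linear maps. It also implies that for every $\varepsilon>0$ there is $\theta>0$ such that
\begin{equation}\label{weighted}
\|\Phi(X)-\Phi(X')\|^2\le\varepsilon\big(\cN(X)+\cN(X')\big)\quad\text{for all $\theta$-close }X,X'.
\end{equation}
Indeed, when one of the two values of $\cN$ is large, the bound $\|\Phi\|^4\le C\cN$ suffices.

\begin{lemma}\label{conc}
Let $\Phi$ and $\Psi$ be robust, with values in the same spaces.
\begin{itemize}
\item[(a)] For every $\varepsilon>0$ there is $\delta>0$ such that $\limsup_n\E\|\Pi_n(\Phi-\E\Phi)\|^2\le\varepsilon$ for all orthogonal projections $\Pi_n$ of rank at most $\delta n$.
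\item[(b)] $\langle\Phi,\Psi\rangle-\E\langle\Phi,\Psi\rangle\to0$ in $L^1$.
\end{itemize}
\end{lemma}

\textbf{Proof.} Fix $\Lambda$ and $\varepsilon$, and take $\theta$ from the definition. Partition $\{\cN\le\Lambda\}$ into at most $C_{\Lambda,\varepsilon}^{\delta n}$ sets, on each of which $\Pi_n\Phi$ varies by at most $\varepsilon$. For small $\delta$, the sets of probability less than $e^{-\theta^2n/4}$ have total probability $o(1)$.

The bounded differences inequality \cite{McD} implies that two sets of probability at least $p$ are at Hamming distance at most $\sqrt{2n\log(1/p)}$. Any two of the remaining sets therefore contain $\theta$-close samples. Hence $\Pi_n\Phi$ varies by at most $3\varepsilon$ on an event of probability at least $1-C/\Lambda-o(1)$.

Compare two independent samples and use the bound on fourth moments. The upper limit in (a) is then at most $9\varepsilon^2+C\Lambda^{-1/2}$, which can be made arbitrarily small. For (b), apply the same argument to the real statistic $\langle\Phi,\Psi\rangle$, which is bounded in $L^2$, using the sum of the two functions $\cN$. \qed

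\medskip
Let $\cP_t=P_t^{\otimes n}$, and let $\cL$ be the sum of $L$ over the $n$ coordinates. Equip $(\R^d)^n$ with the squared norm $\frac1n\sum_i|v_i|^2$. Define
\[
\Phi^\tau=h^{-1}\big(n\nabla_i\cP_{\tau h^2}\cC\big)_{i\le n},\qquad\text{so that }\Phi^0=(V_i/h)_{i\le n}.
\]
For $\kappa\in(0,1)$ and $s=\kappa h$, define also the matrix field
\[
Y_\kappa(y)=(1-s)^2\int_0^1t\int k_s(T_t(x),y)\,D(x)\otimes D(x)\,d\mu(x)\,dt.
\]

\begin{proposition}\label{robust}
For fixed $\tau\ge0$, the statistic $\Phi^\tau$ is robust. For fixed $\kappa$, the statistic $h^{-2}Y_\kappa$ is robust in $L^2(\Omega;\R^{d\times d})$.
\end{proposition}

\textbf{Proof.} Let $l_i$ be the distance from $X_i$ to the nearest other sample point. Put
\[
\cN=1+h^{-8}\|D\|_8^8+h^{-8}\|Z\|_4^4+h^{-4}\|\varphi\|_2^2+\frac1n\sum_i\frac h{l_i},
\]
with $\cN=\infty$ if two points coincide. We have $\E\cN\le C$, by Theorem \ref{pot}, Lemma \ref{Zlem}, \eqref{upper} and the bound $\Prob(l_1<th)\le Ct^d$. The required bounds on the norms of $\Phi^0$ and $h^{-2}Y_\kappa$ follow from \eqref{cell} and from $|Y_\kappa|\le C\kappa^{-d}Z$.

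Let $X$ and $X'$ be $\theta$-close samples in $\{\cN\le\Lambda\}$. Mark the objects attached to $X'$ by primes. The duality gap
\[
\Delta(x)=\varphi(x)+\tfrac12|x-T'(x)|^2-b(T'(x))
\]
is nonnegative. So is the gap $\Delta'$ obtained by exchanging the two samples. By \eqref{dual},
\[
\int(\Delta+\Delta')\,d\mu=\int(b-b')\,d(\mu_n-\mu_n').
\]
Apply Lemma \ref{mono}(c) with $y=T(z)$ and with $y=T'(z)$. It shows that $b$ and $b'$ have norm at most $C_\Lambda h^2$ in $L^2(\mu_n+\mu_n')$. Only the changed points contribute to the last integral. Hence
\begin{equation}\label{gap}
\int\Delta\,d\mu\le C_\Lambda\theta^{1/2}h^2.
\end{equation}

If $B(x,\varepsilon_1h)\subset A_i$, then $\psi$ is affine on this ball, with gradient $T(x)$. Restricting the minimum in \eqref{bdef} to the ball gives $\Delta(x)\ge\varepsilon_1h|T(x)-T'(x)|$.

We bound the measure of the other points $x$. By \eqref{cell}, the cells of diameter greater than $Mh$ have total measure at most $C_\Lambda M^{-8}$. In a convex cell of diameter at most $Mh$, the points within $\varepsilon_1h$ of its boundary have measure at most $C\varepsilon_1M^{d-1}h^d$. With \eqref{gap}, we get
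\[
\mu\big(|T-T'|>\varepsilon_2h\big)\le C_\Lambda M^{-8}+C\varepsilon_1M^{d-1}+\frac{C_\Lambda\theta^{1/2}}{\varepsilon_1\varepsilon_2}.
\]
Choose $M$, then $\varepsilon_1$, then $\theta$. It follows that $(D-D')/h\to0$ in measure as $\theta\to0$, uniformly in $n$ and in the samples. The $L^8$ bound gives the same convergence in $L^2$.

Let $E$ be the set of points whose cells have different indices in the two samples. If $x\in A_i\cap A_j'$ with $i\ne j$, then either $X_j'\ne X_j$ or $|T(x)-T'(x)|\ge l_i$. At most $\Lambda\varepsilon_2n$ indices satisfy $l_i\le\varepsilon_2h$. So $\mu(E)\to0$ uniformly as well. By Cauchy--Schwarz on $A_i\cup A_i'$,
\[
\frac1n\sum_i|V_i-V_i'|^2\le2\|D-D'\|_2^2+2\int_E\big(|D|^2+|D'|^2\big)d\mu.
\]
Thus $\Phi^0$ is robust.

Next, $\int|k_s(a,y)-k_s(a',y)|\,dy\le C|a-a'|/s$. This gives
\[
\|Y_\kappa-Y_\kappa'\|_1\le C_{\Lambda,\kappa}\,h\|D-D'\|_2.
\]
Interpolation with the $L^4$ bound shows that $h^{-2}Y_\kappa$ is robust.

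Finally let $t=\tau h^2>0$, and let $X,X'$ agree outside a set $I$ of at most $\theta n$ indices. Move each coordinate independently with the kernel $P_t$, using the same moves for both samples outside $I$. Call the results $\widetilde X$ and $\widetilde X'$, and let $\widetilde\E$ denote expectation over the moves. For $i\notin I$, apply the second bound of \eqref{heat} in the $i$th coordinate:
\[
n^2\big|\nabla_i\cP_t\cC(X)-\nabla_i\cP_t\cC(X')\big|^2\le C\,\widetilde\E\big|V_i(\widetilde X)-V_i(\widetilde X')\big|^2.
\]
In the same way, $n^2|\nabla_i\cP_t\cC(X)|^2\le C\,\widetilde\E|V_i(\widetilde X)|^2$ for every $i$. Also, \eqref{cell} gives $\frac1n\sum_{i\in I}|V_i|^2\le C\theta^{1/2}h^2\cN$. These bounds and \eqref{weighted} for $\Phi^0$ show that $\Phi^\tau$ is robust, with $\cP_t\cN$ in place of $\cN$. \qed

\medskip
The field $Y_\kappa$ enters through an exact identity. For $\gamma\in L^2(\mu)$ of mean zero, put $\eta=L^{-1}\gamma$ and
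\[
J_\kappa(\gamma)=\frac1n\sum_iV_i\cdot\nabla S_s\eta(X_i)=\int D\cdot\nabla S_s\eta(T)\,d\mu,\qquad s=\kappa h.
\]
Apply the formula $p'(1)=p(1)-p(0)+\int_0^1tp''(t)\,dt$ to $p(t)=S_s\eta(T_t(x))$. We obtain
\begin{equation}\label{ward}
J_\kappa(\gamma)=\int S_sL^{-1}\gamma\,d(\mu_n-\mu)+h^2\langle\Psi_\kappa,\gamma\rangle_{L^2(\mu)}.
\end{equation}
Here $\Psi_\kappa$ is the function of mean zero that represents the linear form
\[
\gamma\longmapsto h^{-2}\int_\Omega\operatorname{tr}\big(Y_\kappa\nabla^2L^{-1}\gamma\big).
\]
By \eqref{ell}, $\Psi_\kappa$ is a bounded linear image of $h^{-2}Y_\kappa$. It is therefore robust.

\begin{proposition}\label{low}
We have
\[
\lim_{\tau\to\infty}\limsup_{n\to\infty}\E\big[(\cP_{\tau h^2}(F-F_1))^2\big]=0.
\]
\end{proposition}

\textbf{Proof.} Let $K=\beta h^{-2}$, and let $H_K$ be the span of the $e_k$ with $0<\lambda_k\le K$. Let $F_m^K$ be obtained by projecting the kernel of $F_m$ onto $H_K^{\otimes m}$. Expand in products of eigenfunctions. By \eqref{upper}, for every $M$,
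\[
\E\big[(\cP_{\tau h^2}(F-F_1))^2\big]\le\frac CM+Ce^{-2\beta\tau}+\sum_{m=2}^M\E\big[(F_m^K)^2\big].
\]
So it suffices to prove that, for fixed $m\ge2$,
\begin{equation}\label{lowm}
\lim_{\beta\to0}\limsup_{n\to\infty}\E\big[(F_m^K)^2\big]=0.
\end{equation}

We may assume $F_m^K\ne0$. Normalize it to a statistic $G$ of variance one, with kernel $a$. The $L^2$ norm of $F_m^K$ equals $\E[\cC G]/\sigma$. Define a random element of $H_K$ by
\[
\gamma(y)=\sum_{i_2,\dots,i_m\ \mathrm{distinct}}a(y,X_{i_2},\dots,X_{i_m}).
\]
Let $\gamma_i$ be the same sum with the index $i$ excluded. Then $G=\sum_i\gamma_i(X_i)$, and $\gamma_i$ is independent of $X_i$. Orthogonality and \eqref{iso} give
\begin{equation}\label{gam}
\E\gamma=0,\qquad\E\|\gamma\|_2^2+\E\|\gamma_i\|_2^2\le\frac Cn,\qquad\E\|\gamma-\gamma_i\|_2^2\le\frac C{n^2}.
\end{equation}
Integrating by parts in $X_i$, we find
\[
\E[\cC G]=\frac1n\sum_i\E\big[V_i\cdot\nabla L^{-1}\gamma_i(X_i)\big].
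\]

We make two replacements, using $\E|V_i|^2\le Ch^2$. First replace $\nabla L^{-1}$ by $\nabla S_sL^{-1}$, with $s=\kappa h$. By \eqref{smooth}, \eqref{ell} and \eqref{gam}, the error is at most $Chs/\sqrt n=C\kappa\sigma$.

Then replace $\gamma_i$ by $\gamma$. By \eqref{spec}, every $\zeta\in H_K$ satisfies
\[
\|\nabla S_sL^{-1}\zeta\|_\infty\le\|\nabla L^{-1}\zeta\|_\infty\le CK^{(d-2)/4}\|\zeta\|_2.
\]
The second error is thus at most $ChK^{(d-2)/4}/n=C\beta^{(d-2)/4}\sigma$.

We are left with $\E J_\kappa(\gamma)$, which we estimate by \eqref{ward}. The first term of \eqref{ward} is a random linear form on $H_K$. Its expected squared norm is at most
\[
\frac Cn\sum_{0<\lambda_k\le K}\lambda_k^{-2}\le C\beta^{(d-4)/2}h^4.
\]
It therefore contributes at most $C\beta^{(d-4)/4}\sigma$. Since $\E\gamma=0$, the second term contributes at most
\[
C\sigma\big(\E\|\Pi(\Psi_\kappa-\E\Psi_\kappa)\|_2^2\big)^{1/2},
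\]
where $\Pi$ is the projection onto $H_K$. The rank of $\Pi$ is at most $C\beta^{d/2}n$, so Lemma \ref{conc}(a) applies. Let $n\to\infty$, then $\beta\to0$, then $\kappa\to0$. This proves \eqref{lowm}. \qed

\medskip
\textbf{Proof of Theorem \ref{main} for $d\ge5$.} By \eqref{upper} and Proposition \ref{lower}, the variance $v_n=\E F^2$ stays between two positive constants. This gives the stated order of $\Var W_n$.

Write $F_1=n^{-1/2}\sum_ia(X_i)$, where $\|a\|_2\le C$. Fix $\tau>0$, put $t_0=\tau h^2$, and define
\[
H=\int_0^{t_0}\cP_tF\,dt+\cL^{-1}\cP_{t_0}F_1,\qquad\Gamma=\sum_i\nabla_iF\cdot\nabla_iH.
\]
Then $\cL H=F-R$, where $R=\cP_{t_0}(F-F_1)$. Moreover,
\[
\Gamma=\int_0^\tau\langle\Phi^0,\Phi^{\tau'}\rangle\,d\tau'+\frac1{nh^2}\sum_iV_i\cdot\nabla L^{-1}P_{t_0}a(X_i).
\]

We claim that $\Gamma-\E\Gamma\to0$ in $L^1$. For the integral, this follows from Proposition \ref{robust}, Lemma \ref{conc}(b) and dominated convergence. By \eqref{smooth} and \eqref{ell}, the second term differs from $h^{-2}J_\kappa(P_{t_0}a)$ by at most $C\kappa$ in $L^1$. By \eqref{ward}, the latter equals $\langle\Psi_\kappa,P_{t_0}a\rangle$ up to a term of $L^2$ norm at most $Ch^{-2}n^{-1/2}$. This tends to zero because $d\ge5$. Lemma \ref{conc}(b) applies to $\Psi_\kappa$ and the bounded deterministic vector $P_{t_0}a$. Since $\kappa$ is arbitrary, the claim follows.

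Let $\chi_n(\theta)=\E e^{\mathrm i\theta F}$. Integration by parts gives
\[
\E\big[(F-R)e^{\mathrm i\theta F}\big]=\mathrm i\theta\,\E\big[\Gamma e^{\mathrm i\theta F}\big],\qquad\E\Gamma=v_n-\E[FR].
\]
Therefore
\[
\big|\chi_n'(\theta)+\theta v_n\chi_n(\theta)\big|\le|\theta|\,\E|\Gamma-\E\Gamma|+C(1+|\theta|)(\E R^2)^{1/2}.
\]
Let $n\to\infty$ and then $\tau\to\infty$. By Proposition \ref{low}, the left side tends to zero uniformly on compact sets. Since $\chi_n(0)=1$, it follows that $\chi_n(\theta)-e^{-v_n\theta^2/2}\to0$ uniformly on compact sets. Hence $F/\sqrt{v_n}$ converges in law to $N(0,1)$. \qed

\end{document}
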